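\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{lmodern}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand*{\eps}{\varepsilon}
\newcommand*{\EE}{\mathbb{E}}
\newcommand*{\ZZ}{\mathbb{Z}}
\newcommand*{\cB}{\mathcal{B}}
\newcommand*{\cD}{\mathcal{D}}
\newcommand*{\cQ}{\mathcal{Q}}
\renewcommand*{\Pr}{\mathbb{P}}
\let\le\leqslant
\let\ge\geqslant

\begin{document}

\title{Packing Latin transversals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1995, Alon, Spencer and Tetali proved that an $n\times n$ array in which no symbol occurs more than $\eps n$ times can be partitioned into Latin transversals, provided $n$ is a power of $2$. They left open whether this is true for every $n$. We show that it is.

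We obtain this from a general result on designs with conflicts. Given any graph of maximum degree at most $\eps n$ on the $n^3$ possible entries of a Latin square of large order $n$, some Latin square is an independent set of that graph. One may in addition forbid an $\eps$-fraction of the entries in every line. Analogous statements hold for sets of mutually orthogonal Latin squares, for one-factorisations of complete graphs, and for Steiner systems $S(2,k,n)$. In each case the bound on the maximum degree is best possible up to the value of $\eps$.

The problem for arrays is an analogue of list packing, in which disjoint colourings are sought all at once rather than one after another.
\end{abstract}

\section{Introduction}

Imagine that each of $n$ teams must visit each of $n$ stations over the course of $n$ rounds, and that every visit ties up one specified tool. If no tool is in heavy demand, then it is not hard to schedule one round. A whole timetable is a different matter, since the last rounds must be assembled from whichever visits the earlier ones have left over. Is light demand still enough? This is the question we answer here.

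An \emph{array of order $n$} is an $n\times n$ matrix of symbols. It is \emph{$b$-bounded} if every symbol occurs at most $b$ times. A \emph{transversal} is a set of $n$ cells, one from each row and one from each column, and it is \emph{Latin} if its symbols are distinct. In the paper that introduced the lopsided local lemma, Erd\H{o}s and Spencer~\cite{ErSp91} proved that every $\frac{n-1}{16}$-bounded array has a Latin transversal. The constant has since been improved, see e.g.~\cite{BFPS11}.

Alon, Spencer and Tetali~\cite{AST95} found that much more is true when $n$ is a power of $2$: for some fixed $\eps>0$, the cells of every $\eps n$-bounded array can be partitioned into Latin transversals. They noted that the assumption on $n$ can be weakened, but were unable to remove it.

\begin{problem}[\cite{AST95}]\label{prob:AST}
Is there some $\eps>0$ such that, for every $n$, each $\eps n$-bounded array of order $n$ can be partitioned into $n$ Latin transversals?
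\end{problem}

\noindent
To our knowledge this has remained open. Kim, K\"uhn, Kupavskii and Osthus~\cite{KKKO20} and Montgomery, Pokrovskiy and Sudakov~\cite{MPS19} found $(1-o(1))n$ disjoint Latin transversals in $(1-o(1))n$-bounded arrays. Their constant is optimal, but they leave some cells uncovered, and they need a further restriction on how often a symbol occurs within a row or column. Our first result solves Problem~\ref{prob:AST}.

\begin{theorem}\label{thm:AST}
There exists $\eps>0$ such that, for every $n$, each $\eps n$-bounded array of order $n$ can be partitioned into $n$ Latin transversals.
\end{theorem}

\noindent
Apart from the value of $\eps$ this is sharp, as a symbol occurring $n+1$ times rules out such a partition. Any $n$-bounded array with $n\ge1/\eps$ becomes $\eps n$-bounded once each symbol is divided into at most $\lceil 2/\eps\rceil$ new ones. This has the following consequence, which says in particular that every Latin square has an orthogonal mate up to bounded multiplicities.

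\begin{corollary}\label{cor:mate}
There exists $C$ such that every $n$-bounded array of order $n$ can be partitioned into $n$ transversals, none of which contains any symbol more than $C$ times.
\end{corollary}

A partition into $n$ transversals is the same thing as a Latin square, whose entry in a cell names the transversal through that cell. We can find several such partitions that are orthogonal to one another.

\begin{theorem}\label{thm:MOLS}
For every $j\ge1$ there exists $\eps>0$ such that each $\eps n$-bounded array of order $n$ admits $j$ mutually orthogonal Latin squares of order $n$, each of which partitions the array into Latin transversals.
\end{theorem}

In graph theoretic terms, Theorem~\ref{thm:AST} decomposes an edge-coloured $K_{n,n}$ into rainbow perfect matchings. The method also applies to complete graphs and to Steiner systems.

\begin{theorem}\label{thm:Kn}
There exists $\eps>0$ such that, for every even $n$, each $\eps n$-bounded edge-colouring of $K_n$ admits a one-factorisation into rainbow perfect matchings.
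\end{theorem}

\begin{theorem}\label{thm:Steiner}
For every $k\ge3$ there exists $\eps>0$ such that, for every $k$-admissible $n\ge k$, each $\eps n^{k-2}$-bounded colouring of the $k$-subsets of $[n]$ admits a rainbow Steiner system $S(2,k,n)$.
\end{theorem}

\noindent
The exponent $k-2$ cannot be increased, since a rainbow system needs of the order of $n^2$ colours. All of these results are instances of a single theorem, which we state in Subsection~\ref{sub:general}.

\subsection{Basic terminology}

We write $[n]=\{1,\dots,n\}$. A colouring is \emph{$b$-bounded} if it uses each colour at most $b$ times, and a set is \emph{rainbow} if its members have distinct colours. Two Latin squares of the same order are \emph{orthogonal} if each ordered pair of symbols appears in exactly one cell when they are superimposed. A \emph{one-factorisation} of a graph is a partition of its edges into perfect matchings. A \emph{Steiner system} $S(2,k,n)$ is a family of $k$-subsets of an $n$-set such that every $2$-subset lies in exactly one of them. We call $n$ \emph{$k$-admissible} if $k-1$ divides $n-1$ and $k(k-1)$ divides $n(n-1)$. The maximum degree of a graph $F$ is $\Delta(F)$.

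\subsection{From list packing to designs}\label{sub:general}

Our problem is related to the work of Cambie, Cames van Batenburg, Davies and Kang~\cite{CCDK24} on list packing. They regard a family of disjoint colourings as one object, namely a partition of a vertex-partitioned auxiliary graph into independent transversals. In their theorem on bipartite graphs they build all the colourings in parallel from independent random permutations, and control the outcome with the local lemma. They also propose that the hypotheses be placed on the auxiliary graph alone, for instance on its maximum degree. See~\cite{Zha26} for recent work on such packings.

Problem~\ref{prob:AST} has this form. The parts are the rows, and two cells in different rows are adjacent if they share a column or a symbol. However, the parts have size $n$ while the degrees can be about $(1+\eps)n$, and no general packing theorem can hold in that range. We therefore keep the column constraints as part of the structure to be built, and impose a degree condition only on the remaining conflicts. The following language covers all our settings.

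Fix $k\ge3$. A \emph{frame of order $t$} is a sequence $(V_1,\dots,V_k)$ of sets, called its \emph{sides}, of one of three types.
\begin{itemize}
\item[(T)] The sides are pairwise disjoint and have size $t$.
\item[(S)] The sides are all equal and have size $t$, where $t$ is $k$-admissible.
\item[(F)] We have $k=3$, $t$ is odd, $V_1=V_2$ has size $t+1$, and $V_3$ is disjoint from $V_1$ and has size $t$.
\end{itemize}
The elements of the sides are \emph{points}. A \emph{block} is a $k$-element set $\{x_1,\dots,x_k\}$ with $x_i\in V_i$ for all $i$, and a \emph{pair} is a $2$-subset of a block. A \emph{design} is a set of blocks containing every pair exactly once. A design of type (T) amounts to $k-2$ mutually orthogonal Latin squares, with rows $V_1$ and columns $V_2$. One of type (S) is a Steiner system. One of type (F) is a one-factorisation of $K_{t+1}$ whose matchings are named by $V_3$.

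\begin{theorem}\label{thm:main}
For every $k\ge3$ there exist $\eps>0$ and $n_0$ such that the following holds for each frame of order $n\ge n_0$. Let $\cB$ be a set of blocks such that every pair lies in at most $\eps n^{k-2}$ members of $\cB$, and let $F$ be a graph on the set of blocks with $\Delta(F)\le\eps n^{k-2}$. Then the frame has a design that is disjoint from $\cB$ and independent in $F$.
\end{theorem}

\noindent
We call the members of $\cB$ \emph{forbidden}. Note that nothing is assumed about how the edges of $F$ are distributed.

With $\cB$ and $F$ empty, Theorem~\ref{thm:main} reduces to classical existence theorems of Chowla, Erd\H{o}s and Straus~\cite{CES60} and Wilson~\cite{Wil75}. We use results of this kind as an ingredient. For Latin squares with only $F$ empty, it is the theorem of Andr\'en, Casselgren and \"Ohman~\cite{ACO13} on avoiding arrays, which confirmed a conjecture of H\"aggkvist. Very general systems of conflicts can be handled if one is content with approximate designs~\cite{DePo22,GJKKL24}, and exact designs avoiding certain small configurations have been obtained by absorption~\cite{KSSS24,LePo26}. We are not aware of an earlier exact result for all large orders that allows an arbitrary graph $F$ of this degree.

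Let us deduce the results stated earlier.

\begin{proof}[Proof of Theorems~\ref{thm:AST}, \ref{thm:MOLS}, \ref{thm:Kn} and~\ref{thm:Steiner}]
In each case we may assume that $n$ is large, because for small enough $\eps$ the hypothesis cannot otherwise be met. We take $\cB$ empty.

For Theorem~\ref{thm:MOLS}, which contains Theorem~\ref{thm:AST}, use type (T) with $k=j+2$. A block consists of a cell and one point from each of $V_3,\dots,V_k$. Join two blocks if their cells are distinct and carry the same symbol, and they have a common point in $V_3\cup\dots\cup V_k$. Then $\Delta(F)\le\eps n\cdot jn^{j-1}=j\eps n^{k-2}$.

For Theorem~\ref{thm:Kn}, use type (F) and order $n-1$. Join two blocks if they have the same point of $V_3$ and their edges in $K_n$ have the same colour. Then $\Delta(F)\le\eps n$.

For Theorem~\ref{thm:Steiner}, use type (S) and join blocks of the same colour.

Each time, Theorem~\ref{thm:main} applies if $\eps$ is small enough, and it gives the required object.
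\end{proof}

\subsection{Outline of the paper}

We split the frame at random into smaller ones, split those in turn, and continue until so few conflicts remain that a random design on each part will do. Repeated random splitting with the local lemma goes back to Alon's bound on the strong chromatic number~\cite{Alo92}, and it is also the basis of~\cite{AST95}. Two things are needed to carry it out for every $n$ and every $F$.

First, the splitting must not depend on the arithmetic of $n$. In Section~\ref{sec:split} we use the singular direct product, a classical construction in design theory (see~\cite{CoDi07}). It creates frames with holes, and we arrange that the holes stay bounded however often we split.

Second, the conflicts may be very unevenly spread, so that the fate of a single point decides many of them. In Section~\ref{sec:random} we prove a concentration bound that sets such points aside. In Section~\ref{sec:round} we use it to show that one round of splitting reduces both the degrees and a second quantity, the load. In Section~\ref{sec:finish} we iterate, first to bring the degrees down and then to bring the load down, and we complete the proof of Theorem~\ref{thm:main}.

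\subsection{Further preliminaries}

We use the following standard form of the local lemma.

\begin{theorem}[\cite{ErLo75}, see~\cite{AlSp16}]\label{thm:LLL}
Consider finitely many events, each determined by a specified subset of a family of independent random variables. Suppose that for each event $A$, the probabilities of the events that share a variable with $A$, including $A$ itself, sum to at most $1/4$. Then with positive probability none of the events occurs.
\end{theorem}

\noindent
We also use the Azuma--Hoeffding inequality (see~\cite{AlSp16}): a martingale whose $i$th step has absolute value at most $c_i$ exceeds its initial value by more than $z$ with probability at most $\exp(-z^2/(2\sum_ic_i^2))$.

Finally, we need three known existence results. A \emph{$K_k$-decomposition} of a graph is a partition of its edges into copies of $K_k$.

\begin{theorem}\label{thm:known}
For every $k\ge3$ there is some $c>0$ such that the first two statements below hold for all sufficiently large $t$.
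\begin{enumerate}[label=\textup{(\alph*)}]
\item \textup{(\cite{BKLOT17,Mon17})} A $k$-partite graph with parts of size $t$ has a $K_k$-decomposition if every vertex has equally many neighbours in each of the other parts, and this number is at least $(1-c)t$.
\item \textup{(\cite{BKLO16})} A graph on $t$ vertices with minimum degree at least $(1-c)t$ has a $K_k$-decomposition if all its degrees are divisible by $k-1$ and its number of edges is divisible by $\binom k2$.
\item \textup{(\cite{Cru74})} If $b\ge2a$, then every one-factorisation of $K_{2a}$ extends to a one-factorisation of $K_{2b}$.
\end{enumerate}
\end{theorem}

\section{Splitting}\label{sec:split}

For the rest of the paper we fix $k\ge3$ and write
\[
r=k-2,\qquad \kappa=k(k-1),\qquad K=2\cdot k!\,(2k)^k.
\]
We also fix a prime $q\equiv1\pmod\kappa$ with $q\ge(2K)^{100}$, large enough that there is a Steiner system $S(2,k,q)$ on the set $\ZZ_q$~\cite{Wil75}. Let $R=\kappa q$. Implicit constants may depend on $k$ and $q$, and $t$ is always assumed to be sufficiently large in terms of them.

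A \emph{piece} is a frame, of order $t$ say, together with a set $H$ of points called its \emph{hole}. The hole is either empty or has an \emph{order} $h$ with $1\le h\le R$, in the following sense.
\begin{itemize}
\item In type (T), it has $h$ points on each side.
\item In type (S), it has $h$ points, and $h\equiv t\pmod\kappa$.
\item In type (F), it has $h+1$ points in $V_1$ and $h$ points in $V_3$, and $h$ is odd.
\end{itemize}
The \emph{blocks} of the piece are the blocks of the frame with at most one point in $H$. Its \emph{pairs} are the pairs of the frame that are not contained in $H$. A \emph{design} on the piece is a set of its blocks containing each of its pairs exactly once.

\begin{lemma}\label{lem:exist}
Every piece of sufficiently large order has a design.
\end{lemma}

\begin{proof}
For types (T) and (S), apply Theorem~\ref{thm:known}(a) or (b) to the graph formed by the pairs. In type (S), the divisibility conditions hold because $t$ and $h$ are both $k$-admissible. For type (F) with a non-empty hole, take a one-factorisation of $K_{t+1}$ that extends one on the hole, and delete the blocks inside the hole. If the hole is empty, any one-factorisation will do.
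\end{proof}

Let $Q$ be a piece of large order $t$ with hole $H$. Choose $u\in[R]$ with $u\equiv t\pmod R$, and write $t=qm+u$. Note that $\kappa$ divides $m$. A \emph{labelling} of $Q$ gives each point a label from $\ZZ_q\cup\{\infty\}$ so that
\begin{itemize}
\item each side has exactly $m$ points with label $a$, for every $a\in\ZZ_q$, and
\item all points of $H$ have label $0$.
\end{itemize}
We write $V_i^a$ for the set of points of $V_i$ with label $a$.

In type (T), a \emph{pattern} is a sequence $(a+b,a+2b,\dots,a+kb)$ with $a,b\in\ZZ_q$ and $b\ne0$. In types (S) and (F), a pattern is any ordering of a block of our fixed $S(2,k,q)$. In all cases the entries of a pattern are distinct. A labelling splits $Q$ into the following \emph{children}.
\begin{itemize}
\item For each $a\in\ZZ_q$, there is a \emph{diagonal} child with sides $V_i^a\cup V_i^\infty$. Its hole is $H$ if $a=0$, and is the set of all points with label $\infty$ otherwise.
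\item For each pattern $(a_1,\dots,a_k)$, there is an \emph{off-diagonal} child with sides $V_1^{a_1},\dots,V_k^{a_k}$ and empty hole. We identify children that differ only in the order of their sides.
\end{itemize}
Observe that the old hole is kept away from the new points at infinity. This is why holes do not grow.

\begin{lemma}\label{lem:split}
Each diagonal child is a piece of order $m+u$ and of the same type as $Q$. Each off-diagonal child is a piece of order $m$ and of type \textup{(T)}. All blocks and pairs of the children are blocks and pairs of $Q$, and every pair of $Q$ is a pair of exactly one child. Consequently, the union of designs on the children is a design on $Q$.
\end{lemma}

\begin{proof}
The first assertion holds because $m+u\equiv u\equiv t\pmod\kappa$, and $\kappa$ is even. The second holds because the entries of a pattern are distinct. The hole $H$ lies in the hole of the diagonal child indexed by $0$, misses the other diagonal children, and meets at most one side of each off-diagonal child. So the blocks and pairs of the children belong to $Q$.

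Now take a pair of $Q$. If both its labels are $\infty$, then it belongs only to the diagonal child indexed by $0$. If its labels lie in $\{a,\infty\}$ for some $a\in\ZZ_q$ and are not both $\infty$, then it belongs only to the diagonal child indexed by $a$.

Otherwise it has two distinct labels in $\ZZ_q$, and can belong only to off-diagonal children. In type (T), exactly one pattern has these two labels in the two relevant positions. In types (S) and (F), exactly one block of $S(2,k,q)$ contains the two labels, and all orderings of it that accommodate the pair give the same child.
\end{proof}

For real $t$, a \emph{$t$-family} is a set $\cQ$ of pieces, no two of which have a common pair, whose orders differ from $t$ by at most $2R$. By a block or pair of $\cQ$ we mean a block or pair of one of its pieces. Each belongs to exactly one piece. Label every piece of $\cQ$ and replace it by its children. The new orders lie between $t/q-3\kappa$ and $t/q+2\kappa+R$, so by Lemma~\ref{lem:split} we obtain a $(t/q)$-family. We call it a \emph{splitting} of $\cQ$. A block of $\cQ$ \emph{survives} if it is a block of the splitting.

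A pair lies in about $t^r/r!$ blocks in type (S), and in about $t^r$ blocks in the other types. To compensate, we give a block $\tau$ of $\cQ$ the \emph{weight} $w(\tau)=r!$ if its piece has type (S), and $w(\tau)=1$ otherwise. We write $w'(\tau)$ for its weight in the splitting, with $w'(\tau)=0$ if it does not survive. A reader interested only in Theorem~\ref{thm:AST} may take $k=3$, in which case all weights are $1$.

\section{On random labellings}\label{sec:random}

Let $\cQ$ be a $t$-family, and label its pieces independently and uniformly at random. Thus on each side of each piece, a fixed multiset of labels is permuted at random among the points outside the hole.

A point may lie in many pieces and receives a separate label in each. We therefore define a \emph{site} to be a piece together with one of its points. Each block of $\cQ$ has $k$ sites, and at most one of them is a \emph{hole site}, that is, lies in the hole of its piece. The labels of hole sites are not random, and we always count them as revealed.

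Suppose that the labels of at most $t^{1/2}$ non-hole sites have been revealed. Each side has $t/q+O(1)$ points with label $a$ or $\infty$, and $t-O(t^{1/2})$ unrevealed points. So for any unrevealed site and any $a\in\ZZ_q$,
\begin{equation}\label{eq:one}
\Pr\big(\text{the label of the site is $a$ or $\infty$}\mid\text{revealed labels}\big)\le\frac{1+t^{-1/3}}q.
\end{equation}

Our first lemma says that two sites of a block can be given away for free.

\begin{lemma}\label{lem:survive}
Let $\tau$ be a block of $\cQ$. Suppose that the labels of at most $t^{1/3}$ non-hole sites have been revealed, and that at most two sites of $\tau$ are revealed. Then the conditional expectation of $w'(\tau)$ is at most $(1+t^{-1/4})\,w(\tau)/q^r$.
\end{lemma}

\begin{proof}
By revealing more, we may assume that exactly two sites of $\tau$ are revealed. They form a pair. By the proof of Lemma~\ref{lem:split}, their labels determine the only child in which $\tau$ can survive.

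If this child is diagonal, indexed by $a$, then the other $r$ sites must all have labels in $\{a,\infty\}$, and the weight of $\tau$ does not change. If it is off-diagonal, then the other $r$ sites must fall into its other $r$ sides, one in each, and the new weight is $1$. There are $r!$ ways to assign them to these sides in type (S), and one way in the other types, so $w(\tau)$ ways in all cases. Now apply~\eqref{eq:one} to the $r$ sites in turn.
\end{proof}

From now on let $\lambda=t^{1/1000}$. Consider at most $M$ random variables $X_1,X_2,\dots$ with values in $[0,k!]$, where each $X_i$ is determined by the labels of a specified set of at most $2k$ sites. The \emph{degree} of a site is the number of indices $i$ for which it is specified. A site is \emph{heavy} if it is a hole site or has degree greater than $M/\lambda$, and it is \emph{light} otherwise. The degrees sum to at most $2kM$, so at most $2k\lambda$ heavy sites are not hole sites.

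\begin{lemma}\label{lem:conc}
Suppose that the conditional expectation of $X=\sum_iX_i$ is at most $\mu$ for every outcome of the labels of the heavy sites. Then
\[
\Pr\big(X>\mu+M\lambda^{-1/4}\big)\le\exp\big(-\Omega(\lambda^{1/2})\big).
\]
\end{lemma}

\begin{proof}
Condition on the labels of the heavy sites. Reveal the light sites one at a time in non-increasing order of degree, and consider the martingale of conditional expectations of $X$.

Suppose that $\sigma$ is the next site and that $a$ and $a'$ are two labels it could receive. Take a uniformly random completion in which $\sigma$ has label $a$. Exchange this label with that of a site $\sigma'$, chosen uniformly from the later sites with label $a'$ on the same side of the same piece. The result is a uniformly random completion in which $\sigma$ has label $a'$. The exchange alters $X$ by at most $k!(\deg\sigma+\deg\sigma')\le2\cdot k!\deg\sigma$, and so the step of the martingale at $\sigma$ obeys the same bound.

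Summing over the light sites, we have $\sum_\sigma(\deg\sigma)^2\le(M/\lambda)\cdot2kM$. The lemma follows from the Azuma--Hoeffding inequality.
\end{proof}

We will need to know that few blocks have several heavy sites. Each piece has $O(\lambda)$ heavy sites. Among any two heavy sites of a block, one is not a hole site; there are $O(\lambda)$ choices for it, and it determines the piece. Hence, in the whole of $\cQ$,
\begin{equation}\label{eq:heavy}
\text{at most $O(\lambda^it^{k-i})$ blocks have $i$ or more heavy sites, for $i\in\{2,3\}$.}
\end{equation}

\section{Degrees and load}\label{sec:round}

Fix a frame, a set $\cB$ of forbidden blocks, and a graph $F$ on the blocks. Two blocks with two common points cannot lie in the same design, so we delete any edge of $F$ between such blocks. Thus
\begin{equation}\label{eq:share}
\text{adjacent blocks have at most one point in common.}
\end{equation}
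All families below arise from this frame by repeated splitting. When discussing a family, we disregard all blocks that do not belong to it.

We measure the difficulty of a $t$-family $\cQ$ in two ways. We say that $\cQ$ is \emph{$D$-sparse} if
\begin{itemize}
\item for each pair, the forbidden blocks containing it have total weight at most $Dt^{r-1}$, and
\item for each block, its neighbours in $F$ have total weight at most $Dt^{r-1}$.
\end{itemize}
Next, a \emph{$1$-conflict} at a piece $Q$ is a forbidden block $\tau$ of $Q$. A \emph{$2$-conflict} at $Q$ is an ordered pair $(\tau,\tau')$ of adjacent blocks of $\cQ$ such that $\tau$ is a block of $Q$. We say that $\cQ$ has \emph{load at most $\Lambda$} if, for $s\in\{1,2\}$, there are at most $\Lambda t^{sr}$ $s$-conflicts at each piece. Up to a constant factor, the load bounds the expected number of conflicts at a piece that are realised when we put a random design on every piece.

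A splitting typically divides $D$ by $q$ and the load by $q^2$. We cannot expect the first of these to hold everywhere once $D$ is small, and from then on the second eventually fails too. The important point is that the load then continues to fall, though at a slower rate.

\begin{lemma}\label{lem:round}
Let $t$ be sufficiently large and let $t^{1/100}\le D\le t$. Suppose that $\cQ$ is a $D$-sparse $t$-family with load at most $\Lambda$. Then $\cQ$ has a splitting $\cQ'$ with all of the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\cQ'$ is $(1+t^{-1/5000})(D/q)$-sparse.
\item If $\Lambda\ge Dt^{1/100}$, then $\cQ'$ has load at most $\Lambda q^{-1.99}$.
\item If $\Lambda\ge Dt^{-1/2}$, then $\cQ'$ has load at most $\Lambda q^{-0.99}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Label the pieces at random as in Section~\ref{sec:random}. We bound the probabilities of two kinds of bad event.

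\begin{claim}\label{clm:degree}
Let $S$ be a set of blocks of $\cQ$ of total weight at most $M=Dt^{r-1}$. With probability $1-\exp(-\Omega(\lambda^{1/2}))$,
\[
\sum_{\tau\in S}w'(\tau)\le(1+t^{-1/5000})\,M/q^r.
\]
\end{claim}

\begin{proof}
We apply Lemma~\ref{lem:conc} to the variables $w'(\tau)$ with $\tau\in S$, of which there are at most $M$. Condition on the labels of the heavy sites. Lemma~\ref{lem:survive} applies to every block with at most two heavy sites. By~\eqref{eq:heavy}, the number of other blocks is $O(\lambda^3t^{r-1})=O(Mt^{-7/1000})$. So we may take
\[
\mu=(1+t^{-1/4})M/q^r+O(Mt^{-7/1000}).
\]
Since $\lambda^{-1/4}=t^{-1/4000}$, the claim follows.
\end{proof}

Let $j=2$ if $\Lambda\ge Dt^{1/100}$, and let $j=1$ if $Dt^{-1/2}\le\Lambda<Dt^{1/100}$. If $\Lambda$ is smaller still, then only (i) is required and we omit the next claim. The children of a piece are indexed by elements of $\ZZ_q$ and by patterns, so we can refer to a child before the labels are chosen.

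\begin{claim}\label{clm:load}
Let $Q\in\cQ$, let $Q'$ be one of its children, and let $s\in\{1,2\}$. With probability $1-\exp(-\Omega(\lambda^{1/2}))$, the number of $s$-conflicts at $Q'$ is at most $2Kq^{-j}\Lambda(t/q)^{sr}$.
\end{claim}

\begin{proof}
Every $s$-conflict at $Q'$ comes from one at $Q$. An $s$-conflict $\tau$ or $(\tau,\tau')$ at $Q$ \emph{passes} to $Q'$ if $\tau$ is a block of $Q'$ and, when $s=2$, the block $\tau'$ survives. We apply Lemma~\ref{lem:conc} to the indicators of these events, with $M=\Lambda t^{sr}$. Call a conflict \emph{typical} if $\tau$ has at most $2-j$ heavy sites and, when $s=2$, the block $\tau'$ has at most one.

Condition on the labels of the heavy sites, and consider a typical conflict. The block $\tau$ has at least $r+j$ light sites. Apart from $\infty$, at most $k$ labels are allowed in $Q'$. So by~\eqref{eq:one}, the probability that $\tau$ is a block of $Q'$ is at most $(2k/q)^{r+j}$. If $s=2$, then reveal all the sites of $\tau$. By~\eqref{eq:share}, at most two sites of $\tau'$ are now revealed, and so by Lemma~\ref{lem:survive} it survives with conditional probability at most $2\cdot r!/q^r$. As $r+j\le k$, a typical conflict passes to $Q'$ with probability at most $Kq^{-sr-j}$.

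We next count the atypical conflicts, starting with those in which $\tau$ or $\tau'$ has two heavy sites. If $s=1$, then $Q$ has $O(\lambda^2)$ pairs of heavy sites, each lying in at most $Dt^{r-1}$ forbidden blocks. If $s=2$, then by~\eqref{eq:heavy} there are $O(\lambda^2t^r)$ blocks with two heavy sites, each having at most $Dt^{r-1}$ neighbours. In both cases the count is $O(\lambda^2Dt^{sr-1})$. This is $o(M)$, because $\Lambda\ge Dt^{-1/2}$.

If $j=1$, there are no other atypical conflicts. If $j=2$, we must also count those in which $\tau$ has one heavy site. There are $O(\lambda)$ heavy sites in $Q$, and each lies in $O(t)$ pairs and $O(t^{r+1})$ blocks. So this count is $O(\lambda Dt^{sr})$ for both values of $s$. This too is $o(M)$, because now $\Lambda\ge Dt^{1/100}$.

We may therefore take $\mu=(Kq^{-sr-j}+o(1))M$ in Lemma~\ref{lem:conc}, and the claim follows.
\end{proof}

We now define the bad events. For each pair of $\cQ$, we take the failure of Claim~\ref{clm:degree} for the set of forbidden blocks containing it. For each block of $\cQ$, we take the failure of Claim~\ref{clm:degree} for its neighbourhood in $F$. We attach these events to the piece of the pair or block. For each $Q$, $Q'$ and $s$, we take the failure of Claim~\ref{clm:load}, and attach it to $Q$.

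Say that two pieces are \emph{linked} if $F$ has an edge between a block of one and a block of the other. Each piece has $O(t^k)$ blocks, and each block has at most $t^r$ neighbours. So each piece is linked to $t^{O(1)}$ others, and it has $t^{O(1)}$ events attached to it. An event attached to $Q$ is determined by the labellings of $Q$ and of the pieces linked to $Q$. Hence each bad event shares a variable with only $t^{O(1)}$ others, whereas each has probability at most $\exp(-\Omega(t^{1/2000}))$.

By Theorem~\ref{thm:LLL}, there is a choice of labellings for which no bad event occurs. The resulting splitting satisfies (i), as $Dt^{r-1}/q^r=(D/q)(t/q)^{r-1}$. It satisfies (ii) and (iii), as $2K\le q^{0.01}$.
\end{proof}

\section{Completing the design}\label{sec:finish}

In this section we prove Theorem~\ref{thm:main}. We first show that a small constant load is all we need. Let $C=2^r\,r!$ and $\Lambda_0=1/(16C^2)$.

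\begin{lemma}\label{lem:finish}
Let $t$ be sufficiently large and let $\cQ$ be a $t$-family with load at most $\Lambda_0$. Then one can choose a design on each piece of $\cQ$ so that their union is disjoint from $\cB$ and independent in $F$.
\end{lemma}

\begin{proof}
For each piece $Q$, fix a design $\cD_Q$ by Lemma~\ref{lem:exist}. Let $\pi_Q$ be a uniformly random permutation of the points of $Q$ that preserves each side and fixes each point of the hole, independently for different pieces. Select a block $\tau$ of $Q$ if $\pi_Q(\tau)\in\cD_Q$. The selected blocks of $Q$ form a design.

Given a block $\tau$ of $Q$, choose $r$ of its points outside the hole and reveal the images of the other two. These two images lie in exactly one block of $\cD_Q$. So if $\tau$ is to be selected, then there are at most $r!$ possibilities for the images of the $r$ chosen points. Each possibility has probability at most $(2/t)^r$, and so $\tau$ is selected with probability at most $C/t^r$.

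Now let $\tau$ and $\tau'$ be adjacent blocks. We claim that both are selected with probability at most $C^2/t^{2r}$. If they lie in different pieces, this follows by independence. If they lie in the same piece, then by~\eqref{eq:share} each has at least $r$ points that are neither in the hole nor in the other block. Choose $r$ such points from each, reveal the images of the remaining points of $\tau\cup\tau'$, and argue as before.

The bad events are that a given forbidden block is selected, and that both ends of a given edge of $F$ are selected. The probabilities of those involving a fixed permutation $\pi_Q$ sum to at most $(C+C^2)\Lambda_0\le1/8$. Each bad event involves at most two permutations, so Theorem~\ref{thm:LLL} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n_0$ be sufficiently large, let $\eta=1/n_0$, and let $\eps=\eta/r!$. The given frame, with an empty hole, forms an $n$-family, and this family is $\eta n$-sparse. We split it repeatedly, in three stages, until we reach a family to which Lemma~\ref{lem:finish} applies. By Lemma~\ref{lem:split}, the union of the designs given by that lemma is then a design on the original frame, as required.

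\medskip\noindent
\emph{Stage 1.} Let $t_i=n/q^i$ and
\[
D_i=\eta t_i\prod_{l<i}\big(1+t_l^{-1/5000}\big).
\]
Suppose that we have a $D_i$-sparse $t_i$-family, and that $\eta t_i\ge t_i^{1/100}$. Then $t_i\ge1/\eta=n_0$. As the $t_l$ form a geometric progression and $n_0$ is large, the products defining $D_i$ and $D_{i+1}$ are at most $2$. In particular $t_i^{1/100}\le D_i\le t_i$, and Lemma~\ref{lem:round}(i) gives a $D_{i+1}$-sparse $t_{i+1}$-family.

We stop at the first $i$, possibly $0$, for which $\eta t_i<t_i^{1/100}$, and we write $T=t_i$. Then $T\ge n_0/q$, so $T$ is large. We have a $T$-family that is $D$-sparse, where
\[
D=2T^{0.01}.
\]
Each of its pieces has $O(T^2)$ pairs and $O(T^{r+2})$ blocks. So its load is $O(DT)$, which is at most $T^{1.02}$.

We keep this value of $D$ from now on. All remaining families will be $t$-families with $T^{0.45}\le t\le T$. For these we have $t^{1/100}\le D\le t$, so Lemma~\ref{lem:round} applies, and by (i) they all remain $D$-sparse.

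\medskip\noindent
\emph{Stage 2.} Suppose that we have a $t$-family with $t\ge T^{1/2}$ and with load at most
\[
\Lambda=T^{1.02}(t/T)^{1.99}.
\]
Then $\Lambda\ge T^{0.025}\ge Dt^{1/100}$. By Lemma~\ref{lem:round}(ii), there is a splitting that satisfies the same bound with $t/q$ in place of $t$. We repeat this until we reach a $T'$-family with $T^{1/2}/q\le T'<T^{1/2}$. Its load is at most $T^{0.025}$.

\medskip\noindent
\emph{Stage 3.} Suppose that we have a $t$-family with load at most
\[
\Lambda=T^{0.025}(t/T')^{0.99},
\]
and that $\Lambda>\Lambda_0$. Then $t\ge T'\,T^{-0.03}\ge T^{0.47}/q$, and hence $t/q\ge T^{0.45}$ and $Dt^{-1/2}\le\Lambda_0<\Lambda$. By Lemma~\ref{lem:round}(iii), there is a splitting that satisfies the same bound with $t/q$ in place of $t$. We repeat this until $\Lambda\le\Lambda_0$.

\medskip\noindent
We end with a $t$-family of load at most $\Lambda_0$ with $t\ge T^{0.45}$, and Lemma~\ref{lem:finish} applies to it.
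\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:main} shows that, for designs in which every pair is covered once, a linear proportion of pairwise conflicts can be tolerated whatever the arithmetic of $n$. Our value of $\eps$ is extremely small, and we have not tried to optimise it. We close with three directions that seem to call for other ideas.

\begin{itemize}
\item
\emph{The constant for arrays}. Can every $(1-o(1))n$-bounded array be partitioned into Latin transversals? The approximate decompositions in~\cite{KKKO20,MPS19} give some reason for hope, at least when no symbol is frequent within a row or column.

\item
\emph{The constant for general conflicts}. For Latin squares, Theorem~\ref{thm:main} is false for every $\eps>1/2$. Indeed, Szab\'o and Tardos~\cite{SzTa06} constructed graphs of maximum degree $d$ with $2d$ parts of size $2d-1$ and no independent transversal. For $n=2d-1$, one can identify these parts with the sets of possible entries in $2d$ cells. Is $1/2$ the right constant?

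\item
\emph{Larger conflicts and higher dimensions}. Our designs are assembled from many small subdesigns, so the method is ill suited to forbidding configurations such as $2\times2$ subsquares. Is there a common generalisation of Theorem~\ref{thm:main} and the results on high girth in~\cite{KSSS24}? We would also like to know whether Theorem~\ref{thm:Steiner} extends to systems that cover triples rather than pairs.
\end{itemize}

\end{document}
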